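\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\pf}{\noindent{\bf Proof\,:} }
\newcommand{\eop}{\hfill$\Box$\bigskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{\bf Point Charges with Retarded Interaction\\ and the Vlasov--Maxwell Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We consider $N$ point charges in three dimensions that interact through their
retarded Li\'enard--Wiechert fields, with no self-interaction and no cutoff.
The coupling is $1/N$, and the initial phases are independent with a smooth
density. Each momentum is perturbed by a white noise of amplitude $N^{-\eta}$,
which is not counted as a source of radiation. We prove that, with probability
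tending to one, the motion exists, and that the empirical measure and the
fields converge at a polynomial rate to the solution of the relativistic
Vlasov--Maxwell system. This solution has to be slow compared to light, by a
factor independent of $N$. Collisions at the scale of the classical electron
radius are part of the dynamics.
\end{abstract}

\section{Introduction}

A plasma consists of point charges, but it is usually described by a smooth
density $f(t,x,p)$. If the speed of light, the total charge and the ratio of
charge to mass are set equal to one, this density obeys the relativistic
Vlasov--Maxwell system
\begin{equation}\label{VM}
\begin{gathered}
\partial_tf+v(p)\cdot\nabla_xf+K\cdot\nabla_pf=0,\qquad K=E+v(p)\wedge B,\\
\partial_tE=\nabla\wedge B-4\pi\!\int v f\,dp,\qquad \partial_tB=-\nabla\wedge E,\\
\nabla\cdot E=4\pi\!\int f\,dp,\qquad \nabla\cdot B=0,
\end{gathered}
\end{equation}
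with $v(p)=p/\sqrt{1+p^2}$. Deriving (\ref{VM}) from the motion of point
charges is an old problem of kinetic theory, cf.~\cite{EK,G,L}. We give such a
derivation for slow plasmas in the presence of a vanishing noise.

We begin with the microscopic forces. Consider a unit charge with momentum $q$
on which a force $k$ acts. At the displacement $y\ne0$, and a time $|y|$ later,
it produces the Li\'enard--Wiechert fields $e$ and $n\wedge e$, where
$n=y/|y|$, $u=v(q)$, and
\[ e=\frac1{(1-n\cdot u)^3}\bigg[\frac{(1-u^2)(n-u)}{|y|^2}
   +\frac{n\wedge\big((n-u)\wedge Dv(q)k\big)}{|y|}\bigg]. \]
We write the resulting force on a charge with momentum $p$ as
\[ e+v(p)\wedge(n\wedge e)=A(y,p,q)+M(y,p,q)k. \]
The vector $A$ and the matrix $M$ are smooth for $y\neq0$, and homogeneous in
$y$ of degrees $-2$ and $-1$.

Now let $z_i=(x_i,p_i)$, $i=1,\ldots,N$, be the phases of the charges, and put
$r_{ij}=|x_i-x_j|$. The retarded time $t_{ij}=t_{ij}(t)$ is determined by
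$t-t_{ij}=|y_{ij}|$, where $y_{ij}=x_i(t)-x_j(t_{ij})$. We denote by $A_{ij}$
and $M_{ij}$ the values of $A$ and $M$ at $(y_{ij},p_i(t),p_j(t_{ij}))$. The
equations of motion are
\begin{align}
dx_i&=v(p_i)\,dt,\qquad dp_i=K_i\,dt+\sigma\,dW_i,\label{sde}\\
K_i(t)&=K^{\rm in}(t,z_i(t))+\frac1N\sum_{j\ne i}
   \big[A_{ij}+M_{ij}K_j(t_{ij})\big].\label{force}
\end{align}
Here $K^{\rm in}$ is the Lorentz force of a prescribed free field, and the
$W_i$ are independent Brownian motions in $\R^3$. For $\sigma=0$ these are
Synge's equations \cite{Sy}, that is, the Maxwell--Lorentz equations for point
charges without self-interaction \cite{DH}. We take $\sigma=N^{-\eta}$. The
radiation term in (\ref{force}) contains the whole Lorentz force $K_j$, but it
does not contain the white noise.

In these units the classical electron radius is $1/N$. One expects about
$N^2r^2$ pairs to approach each other within a distance $r$ in unit time. Thus
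deflections by large angles, with forces of order $N$, should persist as
$N\to\infty$. Each such collision sends a short pulse to all other charges, and
the term $M_{ij}K_j$ passes it on without smoothing. Moreover, the delay
equations offer neither a Liouville theorem nor a conserved energy.

For Lipschitz forces the Vlasov limit is due to Braun and Hepp \cite{BH} and
Dobrushin \cite{D}. For the Maxwell field, Golse \cite{G} treats rigid charges
of fixed size and obtains a mollified form of (\ref{VM}). The closest result to
ours is that of Lazarovici \cite{L}, who derives (\ref{VM}), without noise,
from rigid charges of radius at least $N^{-\gamma}$, $\gamma<1/12$. Such
charges are much larger than their typical distance $N^{-1/3}$. Elskens and
Kiessling \cite{EK} outline a program for point charges in a modified
electrodynamics. We know of no earlier proof for point charges with a smooth
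distribution of velocities, with or without noise.

More is known for instantaneous forces in three dimensions. The Coulomb cutoff
was lowered to almost $N^{-1/3}$ in \cite{LP} and to almost $N^{-5/12}$ in
\cite{FP}. Without cutoff, Feng and Wang \cite{FW} treat the Coulomb force with
fixed noise, and Nam and Nguyen \cite{NN} treat weaker singularities with
vanishing noise. Very recently He and Lin \cite{HL} derived the
Vlasov--Poisson equation on a short time interval with neither cutoff nor
noise.

As in \cite{HL}, and in Sinai's cluster dynamics \cite{Si}, we keep the
singular forces inside small groups of particles. Our groups are defined by the
time integral of the squared force, radiation included. What remains of the
force differs from the Vlasov force by much less than $\sigma$ in $L^2$. It can
therefore be removed by a Girsanov transformation on a subset of the particles,
a device we take from \cite{JTT}; see also \cite{La}. Different groups then
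become independent, and we estimate their encounters by translating one group
as a whole, as is done for hard spheres in \cite{BGSS}. In this way the outcome
of a collision never has to be differentiated. Inside a group we use that slow
charges interact almost by Coulomb's law, and that an energy estimate keeps
them slow, as Kunze and Spohn \cite{KS} showed for extended charges.

\section{Main results}

We fix $T>0$ and a solution of (\ref{VM}) on $[0,T]$ such that
$$ 0\le f\in C^2_c([0,T]\times\R^6),\qquad \int f_0=1,\qquad
   E,B\in C^1_b([0,T]\times\R^3), \eqno{(H)} $$
where $f_0=f(0)$. Its characteristics are denoted by $Z(t,z)$. Let
\[ a=\max_{{\rm supp}f_0}|p|+\int_0^T\|E(t)\|_\infty\,dt,\qquad
   b=\int_0^T\|B(t)\|_\infty\,dt . \]
Then $|p|\le a$ on the support of $f$. Our slowness assumption is
$$ a(1+b)\le a_0, \eqno{(S)} $$
with an absolute constant $a_0\le1/2$. We also fix $\eta\in\,]0,1/100]$, and
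$R\ge1$ such that $|x|\le R-T$ on ${\rm supp}f_0$. Constants $C,c>0$ may depend
on these data but not on $N$, which is always taken large.

For $t\le0$ we put $f(t,x,p)=f_0(x-tv(p),p)$ and $K=0$. Consider a random
world line $z(s)$, in uniform motion for $s\le0$, whose phase at time $s$ has a
continuous density $\varrho(s)$. If $s_*$ is its retarded time seen from
$(t,x)$, then for $\Gamma\in C_c$
\begin{equation}\label{cone}
\Ex\,\Gamma(s_*,z(s_*))=\iint (1-n\cdot v(q))\,
  (\Gamma\varrho)(t-|y|,x-y,q)\,dy\,dq .
\end{equation}
To see this, integrate against a test function of $t$ and substitute
$t=s+|x-x(s)|$. Accordingly, the average of the Li\'enard--Wiechert forces over
the characteristics is the bounded function
\[ K^{\rm ret}(t,x,p)=\iint(1-n\cdot v(q))\,
   \big[A(y,p,q)+M(y,p,q)K\big]f\,dy\,dq, \]
with $K$ and $f$ evaluated at $(t-|y|,x-y,q)$. Its fields have the same sources
as $(E,B)$. Hence $K^{\rm in}=K-K^{\rm ret}$ is the force of a free field, and
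this is our choice in (\ref{force}).

The initial phases $z_i^0$ are independent with density $f_0$, and independent
of the noise. For $t\le0$ the charges move uniformly and $K_i=0$. Let $\zeta$
be the first time at which $|p_i|\ge1$ for some $i$, or $r_{ij}\le1/N$ for some
$i\ne j$. All such first times are truncated at $T$. While the momenta are
bounded by one, we have
\begin{equation}\label{geom}
\tfrac12r_{ij}\le|y_{ij}|\le4r_{ij},\qquad
\tfrac16\le\frac{dt_{ij}}{dt}\le6,\qquad r_{ij}(t_{ij})\le8r_{ij}(t).
\end{equation}
Up to time $\zeta$ the delays are thus at least $1/(2N)$, and (\ref{force})
determines $K_i$ in finitely many steps as a bounded nonanticipating functional
of the paths. We put $K_i=0$ after $\zeta$. By Girsanov's theorem, (\ref{sde})
then has a weak solution on $[0,T]$ that is unique in law,
cf.~\cite[Section 5.3]{KaS}. The microscopic fields $E_N,B_N$ are the free
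field plus $1/N$ times the fields of all $N$ charges.

Next we define the groups. We use the parameters
\begin{equation}\label{par}
\begin{gathered}
\sigma=N^{-\eta},\quad \delta=\sigma^{3/2},\quad r_0=\sigma^2,\quad
\eps=N^{-1/8},\\
L=\log N,\quad\lambda=L^{3/4},\quad\delta_0=e^{-\lambda T}\delta .
\end{gathered}
\end{equation}
Note that $e^{\lambda T}=N^{o(1)}$. Given a set $S$ of labels and paths
$(z_i)_{i\in S}$, let $J_i^S=0$ for $t\le0$, and for $t>0$ let
\begin{align}
J_i^S(t)&=\frac1N\sum_{j\in S\setminus\{i\}}\one\{w^S_{ij}(t)>\eps\}
   \big[A_{ij}+M_{ij}J^S_j(t_{ij})\big],\label{J}\\
w^S_{ij}(t)&=\frac1{N^2}\int_0^t\bigg(\frac1{r_{ij}^4}
   +\frac{|J_i^S|^2+|J_j^S|^2}{r_{ij}^2}\bigg)ds.\label{w}
\end{align}
Each $w^S_{ij}$ is continuous and strictly increasing, so each indicator
switches at most once. These equations are therefore solved uniquely, step by
step, up to the first time $\zeta_S$ at which, for some $i\neq j$ or some $i$
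in $S$,
\begin{equation}\label{stop}
r_{ij}\le\frac1N,\qquad |p_i|\ge1,\qquad\mbox{or}\qquad
\int_0^t\Big(|J_i^S|+\frac{|J_i^S|^2}N\Big)ds\ge1 .
\end{equation}
After $\zeta_S$ we put $J^S=0$ and keep $w^S$ constant. We call $S$
{\em connected} at time $t$ if the graph $\{w_{ij}^S(t)\ge\eps\}$ on $S$ is
connected. All these objects are nonanticipating, and they are unchanged by a
common translation of the paths.

For $S=\{1,\ldots,N\}$ we omit the superscript. The {\em clusters} at time $t$
are the components of the graph $\{w_{ij}(t)>\eps\}$. If $S$ is a union of
clusters at a time $t\le\zeta_{\{1,\ldots,N\}}$, then uniqueness gives
\begin{equation}\label{local}
\zeta_S\ge t,\qquad J_i^S=J_i\quad\mbox{and}\quad w^S_{ij}=w_{ij}
\quad\mbox{on }[0,t],\quad i,j\in S .
\end{equation}
We define the {\em residual force} $g_i$ by
\begin{equation}\label{split}
K_i=k_i+J_i+g_i,\qquad k_i(t)=K(t,z_i(t)).
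\end{equation}
Let $\tau$ be the smallest of the following three times: the time
$\zeta_{\{1,\ldots,N\}}$; the first time at which $\{w_{ij}\ge\eps\}$ has a
component with more than ten vertices; and the first $t$ with
\begin{equation}\label{boot}
\max_i\|e^{-\lambda s}g_i\|_{L^2(0,t)}\ge\delta_0 .
\end{equation}
Unless stated otherwise, clusters are taken at time $\tau$. They have at most
ten elements, and the one containing $i$ is denoted by $S(i)$. The charge $i$
is {\em single} if $S(i)=\{i\}$, and {\em linked} otherwise. By
(\ref{boot}), $\|g_i\|_{L^2(0,\tau)}\le\delta$ for all $i$.

Put $n_{ij}=(x_i-x_j)/r_{ij}$, with $n_{ij}=0$ if $r_{ij}=0$. Let $\Omega_0$ be
the event that for all $i\ne j$ and $s,t\in[0,T]$
\begin{gather}
r_{ij}(0)\ge N^{-3/4},\qquad
\frac1N\sum_{l\ne i}\frac{\one\{r_{il}(0)\le2r_0\}}{r_{il}(0)}\le\sigma,
\label{ini}\\
|W_i(t)-W_i(s)|\le L\,(|t-s|+1/N)^{1/2},\label{mod}\\
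\Big|\int_0^tn_{ij}\cdot Dv(p_i)\,dW_i\Big|
 +\Big|\int_0^tv(p_i)\cdot dW_i\Big|\le L.\label{mart}
\end{gather}
The first condition fails with probability at most $CN^2N^{-9/4}$. When it
holds, the terms of the sum in (\ref{ini}), including the factor $1/N$, are at
most $N^{-1/4}$, and their total mean is at most $Cr_0^2$. Thus Bernstein's
inequality applies to the truncated terms. The exponential martingale
inequality shows that (\ref{mod}) and (\ref{mart}) fail with probability at
most $N^Ce^{-cL^2}$. Hence $\mathbb P(\Omega_0)\ge1-CN^{-1/4}$.

\begin{lemma}\label{slow}
There is an absolute constant $\Lambda$ such that, for every sufficiently small
absolute $a_0$, the following holds on $\Omega_0$. For each cluster $S$, each
$i\in S$ and all $t\le\tau$,
\begin{gather*}
|p_i(t)|\le\Lambda a,\qquad
\sum_{j,l\in S,\,j<l}\frac1{Nr_{jl}(t)}\le\Lambda a,\\
\int_0^\tau\sum_{j,l\in S,\,j<l}\frac{dt}{Nr_{jl}^2}\le1,\qquad
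\int_0^\tau\Big(|J_i|+\frac{|J_i|^2}N\Big)dt\le\frac12 .
\end{gather*}
\end{lemma}

This is where the repulsion and the slowness enter. The proof is in
Appendix A. We can now state the limit theorem. Let
$\mu_N(t)=N^{-1}\sum_i\delta_{z_i(t)}$, and let ${\cal W}$ be the Wasserstein
distance of order one.

\begin{theorem}\label{main}
There is an absolute constant $a_0>0$ with the following property. Assume $(H)$
and $(S)$, and let $\sigma=N^{-\eta}$ with $0<\eta\le1/100$. Then with
probability at least $1-CN^{-1/50}$ the following statements hold.
\begin{itemize}
\item[(a)] We have $|p_i|<1$ and $r_{ij}>1/N$ on $[0,T]$ for all $i\ne j$. In
particular, (\ref{sde}) and (\ref{force}) are satisfied on the whole interval.
\item[(b)] For all but at most $N^{9/10}$ labels $i$,
\[ \int_0^T|K_i(t)-K(t,z_i(t))|^2dt\le\sigma^3,\qquad
   \sup_{t\le T}|z_i(t)-Z(t,z_i^0)|\le C\sigma\log N. \]
\item[(c)] The empirical measure and the fields satisfy
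\begin{gather*}
\sup_{t\le T}{\cal W}(\mu_N(t),f(t))\le C\sigma\log N,\\
\int_0^T\!\!\int_{|x|\le R}\big(|E_N-E|+|B_N-B|\big)\,dx\,dt
   \le C\sigma^{3/2}\log N .
\end{gather*}
\end{itemize}
\end{theorem}
{\bf Remarks} (i) Condition $(S)$ does not involve $N$. The limit is the full
system (\ref{VM}), with its magnetic field and its radiation. \smallskip

\noindent(ii) Condition $(S)$ allows arbitrarily many dynamical times. Take a
smooth, compactly supported probability density $F$ and any $T_1>0$. Put
$f_0=\ell^{-3/2}F(x/\ell,\ell^{1/2}p)$ and $T=\ell^{3/2}T_1$, and start from
the Coulomb field. After rescaling, the speed of light is $\ell^{1/2}$. By
Schaeffer's theorem on the nonrelativistic limit \cite{Sch}, for large $\ell$
the solution exists on $[0,T]$ and its fields are ${\cal O}(\ell^{-2})$. Hence
$a,b={\cal O}(\ell^{-1/2})$, and $(S)$ holds for every sufficiently large fixed
$\ell$. \smallskip

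\noindent(iii) Our proof needs the noise, and it needs the noise to be absent
from the radiation term. The case $\sigma=0$ remains open. So does the case of
relativistic thermal speeds, for which we have no substitute for
Lemma \ref{slow}.

\section{Clusters and the residual force}

In this section we show that the clusters stay small and that $g_i$ stays below
the threshold (\ref{boot}). The basic tool is the following comparison of laws.

\begin{lemma}\label{girs}
Let $z=(z_1,\ldots,z_m)$ solve, on some filtered probability space,
\[ dx_i=v(p_i)\,dt,\qquad dp_i=(\beta_i(t,z)+h_i)\,dt+\sigma\,dW_i, \]
where $\beta$ is a bounded nonanticipating functional and $h$ is a bounded
progressive process. Let $Q$ be the law of a solution with $h=0$. Assume that
the law of $z(0)$ is at most $D^m$ times the initial law under $Q$, where
$1\le D\le1/\sigma$. Let $\Phi(t,z)\in[0,1]$ be progressive and nondecreasing
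in $t$. Then for every random time $\theta\le T$
\[ \Ex\Big[\Phi(\theta,z)\,;\ \sum_i\int_0^\theta|h_i|^2dt\le Dm\delta^2\Big]
   \le(eD)^m\,\Ex_Q\Phi(T,z)+e^{-m/(8D\sigma)} . \]
\end{lemma}
The proof is in Appendix B. We draw three consequences.

For $|S|\le20$ let $Q_S$ be the law of the isolated system
\[ dx_i=v(p_i)\,dt,\qquad dp_i=\big(K(t,z_i)+J_i^S\big)dt+\sigma\,dW_i,
   \qquad i\in S, \]
whose initial phases are independent with density
$f_*={\rm const}\cdot e^{-|x|}\one\{|p|\le1/2\}$. We write $\Ex_S$ for its
expectation. Note that $f_0\le Cf_*$.

First, let $S_0,\ldots,S_n$ be disjoint sets of this kind, with $m$ elements in
total. If each is a union of clusters, then by (\ref{local}) the true drift of
charge $i$ differs from the isolated one by $g_i$ on $[0,\tau]$. Thus, for a
functional $\Phi$ of these $m$ paths as in Lemma \ref{girs},
\begin{equation}\label{fact}
\Ex\big[\Phi(\tau)\,;\ \mbox{each $S_l$ is a union of clusters}\big]
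\le C^m\,\Ex_{S_0}\cdots\Ex_{S_n}\Phi(T)+e^{-cm/\sigma}.
\end{equation}

Second, let $z+\xi$ denote the translate of all positions in $S$ by
$\xi\in\R^3$. For $|\xi|\le\delta$, the drifts of $z$ and $z+\xi$ under $Q_S$
differ, as functionals of the path, by at most $C\delta$. Their initial
densities are comparable. We apply Lemma \ref{girs} with $\theta=T$ and average
over $\xi$. For every functional $0\le\Phi\le1$ of the paths this gives
\begin{equation}\label{shift}
\Ex_S\Phi(z)\le C\delta^{-3}\,\Ex_S\int_{|\xi|\le1}\Phi(z+\xi)\,d\xi
   +e^{-c/\sigma},\qquad \delta^{-3}\le N^{9/200}.
\end{equation}

Third, for one charge the factor $\delta^{-3}$ can be avoided. The vector field
$(v,K)$ is divergence free, so for each noise path the flow preserves volume.
Therefore
\begin{equation}\label{dens1}
Q_{\{j\}}\big(x_j(t)\in dx,\ |p_j(t)|\le1\big)\le C\,dx .
\end{equation}
The errors $e^{-c/\sigma}$ are smaller than every power of $1/N$. We omit them
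whenever they are summed over polynomially many terms.

\subsection{Size and number of the clusters}

Let $q_m$ be the $Q_S$-probability that a set $S$ with $m$ elements is
connected at time $T$.

\begin{lemma}\label{conn}
For $m\le20$ we have $N^{m-1}q_m\le CN^{-3(m-1)/25}$.
\end{lemma}
\pf We first consider two fixed paths with speeds at most one, and put
$x_{ij}=x_i-x_j$. The points within distance $\rho=N^{-5/8}$ of the curve
$x_{ij}$ fill a volume of at most $C\rho^2$. Outside this tube we integrate in
$\xi$ first, and obtain
\begin{equation}\label{tube}
\int_{|\xi|\le1}\min\Big\{\eps,\int_0^T\frac{dt}{N^2|x_{ij}-\xi|^4}\Big\}d\xi
\le C\eps\rho^2+\frac C{N^2\rho}\le CN^{-11/8}.
\end{equation}
Next, if $u\ge0$ and $\int u\,dt\le2N$, then Minkowski's inequality gives
\[ \Big\|\int_0^T\frac{u\,dt}{N^2|x_{ij}-\xi|^2}\Big\|_{L^{4/3}(|\xi|\le1)}
   \le\frac CN . \]
By Chebyshev's inequality, the set of $|\xi|\le1$ for which the sum of these
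two time integrals reaches $\eps$ therefore has volume at most
\begin{equation}\label{vol}
CN^{-11/8}\eps^{-1}+C(N\eps)^{-4/3}\le CN^{-7/6}.
\end{equation}

We now use induction on $m$, starting from $q_1=1$. Suppose that $m\ge2$ and
that $S$ first becomes connected at time $\theta\le\zeta_S$. The graph
$\{w^S_{ij}(\theta)>\eps\}$ has at least two components, which are joined by
edges with $w^S_{ij}(\theta)=\eps$. Choose a spanning tree of these components.
Let $S''$ be a leaf, and let $S'=S\setminus S''$. As in (\ref{local}), both
sets have their isolated drifts up to $\theta$, and both are connected at
$\theta$.

Apply Lemma \ref{girs} with $Q=Q_{S'}\otimes Q_{S''}$; here $h=0$ up to
$\theta$. For a given partition it remains to bound the $Q$-probability of the
following event. Both sets are connected, and for some $i\in S'$, $j\in S''$
the integral (\ref{w}), formed with $J_i^{S'}$ and $J_j^{S''}$, reaches $\eps$.
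Fix the paths in $S'$ and apply (\ref{shift}) to $S''$. A translation affects
neither $J^{S''}$ nor the connectedness of $S''$. By (\ref{stop}) we may use
(\ref{vol}) with $u=|J_i^{S'}|^2+|J_j^{S''}|^2$. Hence
\[ q_m\le C\delta^{-3}N^{-7/6}\sum_{l=1}^{m-1}q_lq_{m-l}+Ce^{-c/\sigma}. \]
Since $\delta^{-3}N^{-7/6}\le N^{-28/25}$, the claim follows. \eop

\begin{lemma}\label{count}
With probability at least $1-CN^{-1/50}$ the following hold.
\begin{itemize}
\item[(a)] Every component of $\{w_{ij}(\tau)\ge\eps\}$ has at most ten
vertices.
\item[(b)] At most $N^{9/10}$ charges are linked.
\item[(c)] For $0\le t\le\tau$, every ball of radius $r\ge r_0$ contains at
most $CNr^3$ of the points $x_j(t)$.
\end{itemize}
\end{lemma}
\pf (a) In a larger component we can add adjacent clusters one at a time until
we have a connected union of clusters with between 11 and 20 elements. By
(\ref{fact}) and Lemma \ref{conn}, this has probability at most
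$C\sum_{m=11}^{20}N^mq_m\le CN^{-1/5}$.

(b) In the same way, the expected number of linked charges is at most
$C\sum_{m=2}^{10}N^mq_m\le CN^{22/25}$. Now use Markov's inequality.

(c) Since $N^{9/10}\le Nr_0^3$, it suffices to count single charges. Fix $t$
and a ball of radius $3r_0$. By (\ref{fact}) and (\ref{dens1}), the probability
that $t\le\tau$ and that the ball contains $m$ single charges at time $t$ is at
most
\[ \binom Nm\Big((Cr_0^3)^m+e^{-cm/\sigma}\Big)
   \le\Big(\frac{eCNr_0^3}m\Big)^m+\big(Ne^{-c/\sigma}\big)^m . \]
If $m$ is a sufficiently large multiple of $Nr_0^3$, this is at most $2^{1-m}$.
We sum over an $r_0$-net of times and of centers in $\{|x|\le R\}$. As the
speeds are below one, the claim follows for $r=r_0$. Larger balls are treated
by covering. \eop

\subsection{Near forces and collision pulses}

The short-range forces from other clusters, and the radiation from their
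collisions, are bounded by a multiple of
\[ X_i(t)=\frac1N\sum_{j\notin S(i)}\bigg(\frac{\one\{r_{ij}\le2r_0\}}{r_{ij}^2}
   +\frac{|J_j(t_{ij})|}{r_{ij}}\bigg). \]

\begin{lemma}\label{near}
With probability at least $1-C/N$ we have $\|X_i\|_{L^2(0,\tau)}\le\sigma^{7/4}$
for all $i$.
\end{lemma}
\pf Norms and scalar products in this proof are those of $L^2(0,T)$. Fix $i$.
For disjoint sets $S_0\ni i$ and $S$, each with at most ten elements, put
\begin{align*}
\psi_S(t)&=\frac{\one\{t\le\min(\zeta_{S_0},\zeta_S)\}}N\sum_{j\in S}
 \bigg(\frac{\one\{r_{ij}\le2r_0\}}{r_{ij}^2}
 +\one\{r_{ij}\le2R\}\frac{|J^S_j(t_{ij})|}{r_{ij}}\bigg),\\
\phi_S(t)&=\psi_S(t)\,\one\Big\{\int_0^t\psi_S^2\,ds\le C_1\eps\Big\}.
\end{align*}
Then $\|\phi_S\|\le(C_1\eps)^{1/2}\le\sigma^2$. By (\ref{geom}),
\begin{equation}\label{ret}
\int_0^t\frac{|J^S_j(t_{ij}(s))|^2}{r_{ij}(s)^2}\,ds
\le384\int_0^t\frac{|J^S_j(s)|^2}{r_{ij}(s)^2}\,ds .
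\end{equation}
If $S_0$ and $S$ are different clusters, then $w_{ij}(\tau)\le\eps$ for
$j\in S$. For a suitable absolute $C_1$ it follows that $\phi_S=\psi_S$ on
$[0,\tau]$. On this interval $X_i$ is therefore the sum of the $\phi_S$ over
the clusters $S\ne S(i)$.

Fix the paths in $S_0$. Let $\nu=\sum_{m=1}^{10}\nu_m$, where $\nu_m$ is $N^m$
times the law $Q_S$, $|S|=m$, restricted to the event that $S$ is connected. By
Lemma \ref{conn}, $\nu_1$ has mass $N$ and the other $\nu_m$ have mass at most
$CN^{22/25}$. We claim that, uniformly in the fixed paths,
\begin{equation}\label{two}
\Big\|\int\phi_S\,d\nu\Big\|\le C\sigma^2,\qquad
\int\|\phi_S\|^2d\nu\le C\sigma^4 .
\end{equation}

By (\ref{dens1}), $\int\phi_S(t)\,d\nu_1\le Cr_0$. For $m\ge2$ we translate $S$
by $\xi$. At a fixed time $t$, the retarded displacement $y$ is related to
$\xi$ by $x_i(t)-\xi=x_j(t-|y|)+y$. This is a bijection, and its Jacobian has
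modulus $1-n\cdot v\le2$. Thus (\ref{geom}) and (\ref{stop}) give
\[ \int_{|\xi|\le1}\psi_S(t)\,d\xi\le\frac CN\sum_{j\in S}
   \Big(r_0+\int_0^{8R}|J_j^S(t-u)|\,u\,du\Big)\le\frac CN . \]
Apply (\ref{shift}) to $\langle\phi_S,\omega\rangle$, where $\omega\ge0$ and
$\|\omega\|\le1$. By duality, the measures $\nu_m$ with $m\ge2$ contribute at
most $C\delta^{-3}N^{-3/25}\le CN^{-3/40}\le C\sigma^4$ to the first quantity
in (\ref{two}).

For the second quantity we apply (\ref{shift}) to
$\|\phi_S\|^2\le\min\{C_1\eps,\|\psi_S\|^2\}$. The terms with $r_{ij}^{-2}$ are
covered by (\ref{tube}). The terms with $J^S$ occur only for $m\ge2$, and by
(\ref{ret}) and (\ref{stop}) their integral over $\xi$ is at most $C/N$. Hence
\[ \int\|\phi_S\|^2d\nu\le C\delta^{-3}\big(N\cdot N^{-11/8}
   +N^{22/25}N^{-1}\big)\le CN^{-3/40}, \]
and (\ref{two}) is proved.

Now fix an integer $k\ge4/\eta$. Expand $\|X_i\|_{L^2(0,\tau)}^{2k}$ as a sum
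of products of $k$ scalar products on $[0,\tau]$. Sort the terms according to
$S_0=S(i)$, and according to the partition of the $2k$ factors that records
which of them belong to the same cluster. Each product is a nonanticipating,
nondecreasing function of the upper limit of integration, with values in
$[0,1]$. We multiply it by the indicators that the sets involved are connected,
and apply (\ref{fact}).

The sum over $S_0$ gives a factor $\sum_{m\le10}N^{m-1}q_m\le C$. Each block of
the partition gives one integration with respect to $\nu$. We first integrate
the blocks of size one. By linearity this replaces the corresponding factor by
$\int\phi_S\,d\nu$. Then we apply the Cauchy--Schwarz inequality to every
scalar product. A block of size $l\ge2$ contributes
$\int\|\phi_S\|^ld\nu\le C\sigma^{2l}$. Altogether
\[ \Ex\|X_i\|_{L^2(0,\tau)}^{2k}\le C\sigma^{4k}. \]
The asserted bound thus fails for a given $i$ with probability at most
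$C\sigma^{k/2}\le CN^{-2}$. \eop

\subsection{Far forces}

We compare the charges with the independent processes $\bar z_j$ given by
\[ d\bar x_j=v(\bar p_j)\,dt,\qquad
   d\bar p_j=K(t,\bar z_j)\,dt+\sigma\,dW_j, \]
with $\bar z_j=z_j$ for $t\le0$. On $\Omega_0$, Gronwall's lemma gives
\begin{equation}\label{char}
\sup_{t\le T}|\bar z_j(t)-Z(t,z_j^0)|\le C\sigma L ,
\end{equation}
and in particular $|\bar p_j|\le1$. The random flow preserves volume. Hence the
density of $\bar z_j(t)$ is $\bar f(t,z)=\Ex f_0(Y_t)$, where $Y_s$ solves the
equation reversed at time $t$, with $Y_0=z$. It\^o's formula for $f(t-s,Y_s)$
yields
\begin{equation}\label{fbar}
\|\bar f(t)-f(t)\|_\infty\le\tfrac12\sigma^2T\|\Delta_pf\|_\infty .
\end{equation}
It is essential that this error is of order $\sigma^2$, and hence much smaller
than $\delta$.

Put $d=d(t)=\lambda^{-3/2}e^{\lambda t}\delta_0$, so that $r_0\le d\le\delta$.
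For a single charge $J_j=0$ on $[0,\tau]$. By Gronwall's lemma and
(\ref{boot}),
$|z_j(t)-\bar z_j(t)|\le C\int_0^t|g_j|\le C\lambda^{-1/2}e^{\lambda t}\delta_0$.
One more integration improves the bound on the position, so that
\begin{equation}\label{dev}
|p_j(s)-\bar p_j(s)|\le C\lambda d(t),\qquad
|x_j(s)-\bar x_j(s)|\le Cd(t),\qquad s\le t\le\tau .
\end{equation}
As in \cite{LP}, this gain will compensate the logarithmic divergence of
$\int|\nabla_yA|\,dy$.

Let $\chi=0$ on $]-\infty,1]$ and $\chi=1$ on $[2,\infty[$, with $\chi$ linear
in between. For $t\in[0,T]$, $|x|\le R$ and $|p|\le1$ define, with $y=x-x'$,
\[ \Gamma(s,x',q)=\chi(|y|/d)\,\big(1-\chi(|q|)\big)
   \Big[A(y,p,q)+\chi(s/d)\,M(y,p,q)K(s,x',q)\Big]. \]
Let $G_j(t,x,p)$ be the value of $\Gamma$ at the retarded point of $\bar z_j$
seen from $(t,x)$. At that point $|y|\le4R$, and $|G_j|\le C\sigma^{-4}$.

\begin{lemma}\label{lln}
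On $\Omega_0$, apart from an event of probability at most $C/N$, we have for
all such $(t,x,p)$
\[ \Big|\frac1N\sum_{j=1}^NG_j(t,x,p)-K^{\rm ret}(t,x,p)\Big|\le Cd(t). \]
\end{lemma}
\pf We compute $\Ex G_j$ from (\ref{cone}). Replacing $\bar f$ by $f$ costs
$C\sigma^2$, by (\ref{fbar}). On the support of $f$ the cutoffs act only where
$|y|\le2d$ or $0\le t-|y|\le2d$, and removing them costs $Cd$. Thus
$|\Ex G_j-K^{\rm ret}|\le Cd$.

By Hoeffding's inequality, at a fixed $(t,x,p)$ the average deviates from its
mean by more than $\sigma^2$ with probability at most $2\exp(-cN\sigma^{12})$.
We use this on a $1/N$-net. The function $\Gamma$ is Lipschitz in its arguments
and parameters with constant $C\sigma^{-6}$. On $\Omega_0$ the retarded time is
Lipschitz in $(t,x)$. Hence, by (\ref{mod}), $G_j$ changes by at most
$C\sigma^{-6}LN^{-1/2}\le\sigma^2$ when we pass to the nearest point of the
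net. Since $\sigma^{-4}\mathbb P(\Omega_0^c)\le\sigma^2$, the mean $\Ex G_j$
changes by at most $C\sigma^2$. \eop

Let $\Omega_1$ be the part of $\Omega_0$ on which the conclusions of
Lemmas \ref{count}, \ref{near} and \ref{lln} hold. Then
$\mathbb P(\Omega_1)\ge1-CN^{-1/50}$.

\begin{lemma}\label{far}
On $\Omega_1$ we have for all $i$ and $t\le\tau$
\[ \bigg|\frac1N\sum_{j\notin S(i),\ r_{ij}\ge r_0}
   \big[A_{ij}+M_{ij}k_j(t_{ij})\big]-K^{\rm ret}(t,z_i(t))\bigg|\le CLd(t). \]
\end{lemma}
\pf Let $j$ be single, $|x|\le R$, $|p|\le1$ and $r=|x-x_j(t)|$. Let $(s,y,q)$
be the retarded time, displacement and momentum of $z_j$ seen from $(t,x)$, and
let $(\bar s,\bar y,\bar q)$ be those of $\bar z_j$. The function
$s\mapsto s+|x-x_j(s)|$ has slope at least $1/4$. Thus (\ref{dev}) gives
$|s-\bar s|+|y-\bar y|\le Cd$. By (\ref{dev}) and (\ref{mod}),
\[ |q-\bar q|\le C\lambda d+C\sigma L\delta^{1/2}\le C\lambda d , \]
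since $\sigma\delta^{1/2}=\sigma^{7/4}$ and $d\ge\sigma^{3/2}N^{-o(1)}$.

The derivatives of $\Gamma$ with respect to $x'$ and $q$ are bounded by
$C(|y|+d)^{-3}$ and $C(|y|+d)^{-2}$. The factor $\chi(s/d)$ varies only for
$0\le s\le2d$, and $K$ is Lipschitz for positive times. Finally,
$\Gamma(s,z_j(s))$ differs from $A+Mk_j(s)$ only if $|y|\le2d$ or
$0\le s\le2d$. Therefore
\begin{equation}\label{diff}
\big|A+Mk_j(s)-G_j\big|\le C\bigg(\frac{\min\{1,d/r\}}{r^2}
  +\frac{\lambda d}{r^2}+\frac{\one\{|s|\le C_2d\}}r\bigg).
\end{equation}

We take $(x,p)=z_i(t)$, sum over the single $j$ with $r\ge r_0$, and divide by
$N$. By Lemma \ref{count}(c) and a dyadic decomposition, the first two terms
give at most $CLd$ and $C\lambda d$. If $t\le4C_2d$, the third term is
dominated by the first. If $t>4C_2d$, it vanishes unless $r\ge t/8$ and
$\big||x-x_j^0|-t\big|\le2C_2d$. By Lemma \ref{count}(c) at time zero, this
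shell contains at most $CNt^2d$ initial positions. The third term thus gives at
most $Cd$.

The labels that are linked or have $r<r_0$ number at most $CNr_0^3$. Each of
them contributes at most $C/(Nr_0^2)$ to the sum in the present lemma and to
the sum in Lemma \ref{lln}. Their total contribution is at most $Cr_0\le Cd$,
and Lemma \ref{lln} completes the proof. \eop

\subsection{Summary of the estimates}

\begin{lemma}\label{resid}
If the absolute constant $a_0$ is small enough, then on $\Omega_1$
\[ \|e^{-\lambda t}g_i\|_{L^2(0,\tau)}\le\tfrac34\delta_0,
   \qquad i=1,\ldots,N. \]
\end{lemma}
\pf Norms are now taken in $L^2(0,\tau)$. From (\ref{force}), (\ref{J}) and
(\ref{split}) we obtain the identity
\begin{align}
g_i={}&\frac1N\sum_{j\ne i}\Big(\one\{w_{ij}\le\eps\}
   \big[A_{ij}+M_{ij}J_j(t_{ij})\big]+M_{ij}k_j(t_{ij})\Big)
   -K^{\rm ret}(t,z_i)\nonumber\\
&+\frac1N\sum_{j\ne i}M_{ij}\,g_j(t_{ij}).\label{gid}
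\end{align}
For $j\notin S(i)$ the indicator equals one. By Lemma \ref{far}, these terms of
the first line, together with $K^{\rm ret}$, are bounded by $CLd+CX_i$. For
$j\in S(i)$, the term with the indicator has norm at most $C\eps^{1/2}$, by
(\ref{w}) and (\ref{ret}). The term $M_{ij}k_j/N$ has norm at most $CN^{-1/2}$,
by Lemma \ref{slow}. In view of Lemma \ref{near}, the first line multiplied by
$e^{-\lambda t}$ has norm at most
\[ C\big(L\lambda^{-3/2}\delta_0+\sigma^{7/4}+\eps^{1/2}\big)=o(\delta_0). \]

For the second line put $u_j(t)=e^{-\lambda t_{ij}}|g_j(t_{ij})|$. By
(\ref{geom}) and (\ref{boot}) we have $\|u_j\|\le\sqrt6\,\delta_0$. The second
line multiplied by $e^{-\lambda t}$ is bounded by an absolute constant times
\[ \frac1N\sum_{j\ne i}\frac{e^{-\lambda r_{ij}/2}}{r_{ij}}\,u_j . \]
We split this sum into three parts.

The terms with $r_{ij}\ge r_0$ are estimated pointwise by the Cauchy--Schwarz
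inequality. Lemma \ref{count}(c) gives
$N^{-1}\sum_{r_{ij}\ge r_0}e^{-\lambda r_{ij}}r_{ij}^{-2}\le C/\lambda$. Hence
their sum has norm at most $C\lambda^{-1/2}\delta_0$.

Next consider $r_{ij}<r_0$ and $j\notin S(i)$. We have
$\one\{r<r_0\}/r\le2(1/r-1/(2r_0))_+$ and $|\dot r_{ij}|\le2$. Consequently
\[ \sup_{t\le\tau}\frac{\one\{r_{ij}<r_0\}}{r_{ij}}
   \le\frac{2\cdot\one\{r_{ij}(0)\le2r_0\}}{r_{ij}(0)}
   +4\int_0^\tau\frac{\one\{r_{ij}\le2r_0\}}{r_{ij}^2}\,dt . \]
By (\ref{ini}) and Lemma \ref{near}, the sum of these terms has norm at most
$C\sigma\delta_0$.

Finally, for $j\in S(i)$ we use $1/(Nr_{ij})\le\Lambda a_0$ from
Lemma \ref{slow}. There are at most nine such terms. They contribute an
absolute constant times $\Lambda a_0\delta_0$, which is at most $\delta_0/2$
for small $a_0$. \eop

\section{Proof of Theorem \ref{main}}

We choose $a_0$ as in Lemmas \ref{slow} and \ref{resid}, with $\Lambda a_0<1$,
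and work on $\Omega_1$. Let us check that none of the conditions defining
$\tau$ is met at time $\tau$.

Lemma \ref{resid} excludes (\ref{boot}), and Lemma \ref{count}(a) excludes a
large component. Lemma \ref{slow} excludes the second and third conditions in
(\ref{stop}), as well as the first one for two charges in the same cluster. For
charges in different clusters $w_{ij}(\tau)\le\eps$, and thus
\[ \sup_{t\le\tau}\frac1{r_{ij}}\le\frac1{r_{ij}(0)}
   +2\int_0^\tau\frac{dt}{r_{ij}^2}\le N^{3/4}+2N(T\eps)^{1/2}<N . \]
It follows that $\tau=T$ and that (a) holds.

For a single charge $K_i-k_i=g_i$. Hence (b) follows from
Lemma \ref{count}(b), the bound $\|g_i\|_{L^2(0,T)}\le\delta$, (\ref{dev}) and
(\ref{char}).

For (c) we use that $\Ex\,{\cal W}(\mu_N(0),f_0)\le CN^{-1/6}$ for independent
samples from a compactly supported law on $\R^6$ \cite[Theorem 1]{FG}. After
discarding an event of probability at most $CN^{-1/7}$, we may assume that
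${\cal W}(\mu_N(0),f_0)\le\sigma$. The map $Z(t,\cdot)$ is Lipschitz and
transports $f_0$ to $f(t)$. All phases stay in a fixed bounded set, so the
linked charges contribute at most $CN^{-1/10}$ to the distance. Together with
(b), this proves the first bound in (c).

For the fields let $K_N=E_N+v(p)\wedge B_N$ with $|p|\le1$, and let $s_j$ be
the retarded time of $z_j$ seen from $(t,x)$. With $A$ and $M$ evaluated at the
corresponding retarded points,
\begin{align*}
K_N-K={}&\Big(\frac1N\sum_jG_j-K^{\rm ret}\Big)
   +\frac1N\sum_j\big(A+Mk_j(s_j)-G_j\big)\\
&+\frac1N\sum_jM\,(J_j+g_j)(s_j).
\end{align*}
We integrate the absolute value over $t\le T$ and $|x|\le R$. The first term
gives at most $C\delta$, by Lemma \ref{lln}. In the second term the single
charges give at most $CL\delta$, by (\ref{diff}), and the linked charges give
at most $CN^{-1/10}\sigma^{-4}\le C\delta$. In the third term we use the
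retarded displacement as the variable of integration. This bounds it by
\[ \frac CN\sum_j\int_0^T(|J_j|+|g_j|)\,dt\le C(N^{-1/10}+\delta). \]
Taking $p=0$, and then the three coordinate vectors, we obtain the estimates
for $E_N-E$ and $B_N-B$. \eop

\section{Appendix A: Proof of Lemma \ref{slow}}

In this appendix $\lesssim$ denotes an inequality up to an absolute constant
that does not depend on $\Lambda$. We shall choose $\Lambda\ge2$ large, and
then $a_0$ so small that $\Lambda^2a_0$ is less than a small absolute constant.
Since $a>0$ is fixed, every quantity that tends to zero with $N$ may be bounded
by $a^2$.

Fix a cluster $S$, over which all sums run. Put $v_i=v(p_i)$ and
$U=\sum_{i<j}(Nr_{ij})^{-1}$. Initially $|p_i|\le a$ and $U\le45N^{-1/4}$. Let
$t_1\le\tau$ be maximal such that
\begin{equation}\label{hyp}
\max_i|p_i|\le\Lambda a,\qquad U\le\Lambda a\qquad\mbox{on }[0,t_1],
\end{equation}
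and put $I=\int_0^{t_1}\sum_{i<j}(Nr_{ij}^2)^{-1}dt$.

\subsection{Reduction to the Coulomb force}

By (\ref{J}), (\ref{geom}) and (\ref{hyp}),
\[ |J_i(t)|\lesssim\sum_{j\ne i}\frac1{Nr_{ij}^2}
   +\Lambda a\sum_{j\ne i}|J_j(t_{ij})| . \]
The last term can be absorbed both in $L^1$ and in $L^\infty$. Thus
\begin{equation}\label{Jb}
\sum_i\int_0^{t_1}|J_i|\,dt\lesssim I,\qquad
\sup_{t\le t_1}|J_i|\lesssim N(\Lambda a)^2 .
\end{equation}
We have $A(y,0,0)=y/|y|^3$ and $|y_{ij}-(x_i-x_j)|\le\Lambda a|y_{ij}|$. Hence
\[ \big|A_{ij}-n_{ij}r_{ij}^{-2}\big|\lesssim\Lambda a\,r_{ij}^{-2}. \]
Before the indicator in (\ref{J}) switches, the time integral of
$(Nr_{ij}^2)^{-1}$ is at most $(T\eps)^{1/2}$. Moreover,
$\int|g_i|\,dt\le T^{1/2}\delta$ and $\int|E(t,x_i)|\,dt\le a$. Therefore
(\ref{split}) takes the form
\begin{equation}\label{coul}
K_i=\sum_{j\ne i}\frac{n_{ij}}{Nr_{ij}^2}+v_i\wedge B(t,x_i)+e_i,\qquad
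\sum_i\int_0^{t_1}|e_i|\,dt\lesssim a+\Lambda aI .
\end{equation}

\subsection{Bounding the total impulse}

We use the classical counterpart of the interaction Morawetz functional of
\cite{CK},
\[ V=\sum_{i<j}n_{ij}\cdot(v_i-v_j)=\sum_im_i\cdot v_i,\qquad
   m_i=\sum_{j\ne i}n_{ij}. \]
By (\ref{hyp}), $|V|\lesssim\Lambda a$. Differentiating $n_{ij}$ produces the
nonnegative term $|n_{ij}\wedge(v_i-v_j)|^2/r_{ij}$. By (\ref{mart}), the
martingale term and the second-order term in It\^o's formula are
${\cal O}(\sigma L)$. Hence
\begin{equation}\label{mor}
\int_0^{t_1}\sum_im_i\cdot Dv(p_i)K_i\,dt\lesssim\Lambda a .
\end{equation}
The map $x\mapsto x/|x|$ is the gradient of a convex function, so
$n_{ij}\cdot(n_{il}-n_{jl})\ge0$ for $l\ne i,j$. It follows that
\[ \sum_im_i\cdot\sum_{j\ne i}\frac{n_{ij}}{Nr_{ij}^2}
   =\sum_{i<j}\frac{n_{ij}\cdot(m_i-m_j)}{Nr_{ij}^2}
   \ge\sum_{i<j}\frac2{Nr_{ij}^2}. \]
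We insert (\ref{coul}) into (\ref{mor}) and use
$|Dv(p_i)-{\rm id}|\lesssim(\Lambda a)^2$. This gives
$I\lesssim\Lambda a+\Lambda ab+\Lambda aI$. Absorbing the last term and using
$(S)$, we find
\begin{equation}\label{Ib}
I\lesssim\Lambda a(1+b)\le\Lambda a_0 .
\end{equation}

\subsection{Bounding the momenta and the distances}

Let $H=\sum_i\big(\sqrt{1+p_i^2}-1\big)+U$, so that $H(0)\lesssim a^2$. In
It\^o's formula for $H$, the Coulomb forces in (\ref{coul}) cancel against
$\dot U$, and the magnetic force does no work. The noise terms are again
${\cal O}(\sigma L)$. By (\ref{coul}) and (\ref{Ib}), for $t\le t_1$,
\[ H(t)\lesssim a^2+\Lambda a\,(a+\Lambda aI)
   \lesssim\Lambda a^2(1+\Lambda^2a_0)\lesssim\Lambda a^2 . \]
Thus $|p_i|\lesssim\Lambda^{1/2}a$ and $U\lesssim\Lambda a^2$. For large
$\Lambda$ and small $a_0$, both are at most $\Lambda a/2$. This improves
(\ref{hyp}), so $t_1=\tau$ by continuity. The two integral bounds of the lemma
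now follow from (\ref{Ib}) and (\ref{Jb}). \eop

\section{Appendix B: Proof of Lemma \ref{girs}}

Put ${\cal M}_t=\sigma^{-1}\sum_i\int_0^th_i\cdot dW_i$ and
${\cal E}_t=\exp(-{\cal M}_t-\frac12\langle{\cal M}\rangle_t)$. Since $h$ is
bounded, ${\cal E}$ is a martingale. Under
$\tilde{\mathbb P}={\cal E}_T\mathbb P$, the process $z$ solves the equation
with $h=0$, and its initial law is unchanged. By uniqueness in law, the law of
$z$ under $\tilde{\mathbb P}$ is at most $D^mQ$.

Let $\theta'\le T$ be the stopping time at which $\sum_i\int_0^t|h_i|^2ds$
first exceeds $Dm\delta^2$. On the event in the lemma we have
$\theta\le\theta'$, and hence $\Phi(\theta)\le\Phi(\theta')$. Furthermore,
\[ \Ex\big[\Phi(\theta')\,;\ {\cal E}_{\theta'}\ge e^{-m}\big]
   \le e^m\,\Ex\big[{\cal E}_{\theta'}\Phi(\theta')\big]
   =e^m\,\tilde\Ex\,\Phi(\theta')\le(eD)^m\,\Ex_Q\Phi(T). \]
Since $\delta^2=\sigma^3$, we have
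$\langle{\cal M}\rangle_{\theta'}\le Dm\sigma\le m$. Thus
${\cal E}_{\theta'}<e^{-m}$ implies ${\cal M}_{\theta'}>m/2$. By the
exponential martingale inequality, this has probability at most
$\exp(-m/(8D\sigma))$. \eop

\end{document}
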